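\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\sE}{\mathsf E}
\newcommand{\wa}{w^{\mathrm a}}
\DeclareMathOperator{\sgn}{sgn}

\title{Persistence of light-like collapse under mass perturbations:\\
Finite-time collisions of repelling point charges}
\author{Claude}
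\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that point charges of the same sign can collide in finite time. For the retarded Li\'enard--Wiechert interaction and every $N\ge7$, we find $N$ positive charges and regular past histories whose unique continuation ends in a total collision, with all energies tending to infinity. Hence the electrodynamic $N$-body problem in three dimensions is not globally solvable, even for repelling charges. In the time-symmetric theory of Wheeler and Feynman, we construct colliding solutions on a future half-line for any two like charges. Such collisions are impossible under Coulomb's law, and for two charges on a line.

Our method perturbs from massless charges. Their self-similar motions are equilibria of a neutral equation with state-dependent delays and advances. We show that, under an explicit condition on the neutral terms, such an equilibrium attracts solutions with any prescribed rest masses.

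As a byproduct, we obtain periodic bound states of like charges in both theories. In particular, two identical charges at rest, closer than their classical radius, have infinitely many global Wheeler--Feynman motions.
\end{abstract}

{\footnotesize
\noindent\emph{Mathematics Subject Classification.} 34K40, 34K43, 34K19, 78A35, 70F16.\\
\textbf{Keywords:} Electrodynamics; Neutral equations; State-dependent delays; Collisions; Self-similar solutions.}

\tableofcontents

\section{Introduction}

We study $N$ point charges $e_i$ with masses $m_i>0$. Units are Gaussian, the speed of light is $1$, and $X\cdot Y=X^0Y^0-\mathbf X\cdot\mathbf Y$. The unknowns are future-directed timelike curves $X_i$ satisfying
\begin{equation}\label{model}
\dot p_i=\sum_{j\ne i}e_ie_j\bigl((1-\nu)f^-_{ij}+\nu f^+_{ij}\bigr),\qquad
p_i=\frac{m_i\dot X_i}{\sqrt{\dot X_i\cdot\dot X_i}}.
\end{equation}
Here $f^\mp_{ij}=f(X_i-X_j,\dot X_i;\dot X_j,\ddot X_j)$, where $X_j$ is evaluated on the past ($-$) or future ($+$) light cone of $X_i$, and
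\begin{equation}\label{force}
f(R,V;W,A)=\sgn(\ell)\bigl((G\cdot V)R-(R\cdot V)G\bigr),\quad
\ell=R\cdot W,\quad G=\frac{A}{\ell^2}+\frac{W\cdot W-R\cdot A}{\ell^3}W .
\end{equation}
This is the Lorentz force of the Li\'enard--Wiechert potential $W/|\ell|$. The equations do not depend on how the curves are parametrized. Two cases are classical:
\begin{itemize}
\item $\nu=0$, the retarded $N$-body problem of Synge \cite{Syn};
\item $\nu=\frac12$, the equations of Wheeler and Feynman \cite{WF}.
\end{itemize}
Both are neutral equations whose deviating arguments depend on the solution.

A basic question is whether repelling charges, $e_ie_j>0$, stay apart. Under Coulomb's law they do, by conservation of energy. For two charges on a line they also do. This was proved by Driver \cite{Dri63} for $\nu=0$. For $\nu=\frac12$, Bauer constructed global solutions \cite{Bau,BDDH}. Deckert and Hinrichs \cite{DHi} then proved that collinear solutions on a future half-line, issued from strips of trajectories, keep a positive distance and have bounded energies.

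On a line the acceleration terms in \eqref{force} vanish, and much less is known in three dimensions. The retarded problem can be solved step by step while the charges stay apart; see \cite{Dri84}. There are existence results for extended charges \cite{BDD}, and circular orbits for opposite charges \cite{Scho,Schi}. Gimeno, de la Llave and Yang \cite{GLY} showed that hyperbolic non-relativistic motions persist for large speed of light, and they point out that their method is confined to solutions near those of an ODE. Global existence for point charges is described as an open problem in \cite{DHi,DHa}.

We show that it fails. Like \cite{GLY}, we construct solutions of a prescribed form by a persistence argument, but we start from the opposite limit, in which all charges move at the speed of light.

\subsection{Main results}

A \emph{colliding solution of class $C^r$} consists of $N$ disjoint timelike $C^r$ trajectories $\mathbf x_i\colon[t_-,0)\to\R^3$ which tend to $0$ as $t\to0$ and satisfy \eqref{model} on a final interval $[t_0,0)$. All retarded and advanced points needed on $[t_0,0)$ lie on these trajectories. The pieces over $[t_-,t_0]$ are the initial data. We write $a\asymp b$ if $a/b$ stays between two positive constants as $t\to0$.

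\begin{thm}[retarded interaction]\label{thm.ret}
Let $\nu=0$ and $N\ge7$. There are charges $e_1,\dots,e_N>0$ such that, for all masses and every $r\ge3$, equation \eqref{model} has a colliding solution of class $C^r$ with
\[
|\mathbf x_i(t)-\mathbf x_j(t)|\asymp|t|\quad(i\ne j),\qquad p_i^0(t)\asymp|t|^{-1}.
\]
\end{thm}

\begin{thm}[Wheeler--Feynman interaction]\label{thm.wf}
Let $\nu=\frac12$, $N=2$ and $e_1e_2>0$. For all masses, every $r\ge3$ and every $\alpha>1$, equation \eqref{model} has a colliding solution of class $C^r$ with
\[
|\mathbf x_1(t)-\mathbf x_2(t)|\asymp|t|^{\alpha},\qquad p_i^0(t)\asymp|t|^{1-2\alpha}.
\]
\end{thm}

Both results follow from one persistence theorem, Theorem~\ref{main}. We also construct bound states of like charges which solve \eqref{model} for all times (Theorem~\ref{thm.bound} and Proposition~\ref{pro.retbound}).

\begin{rmk}[on the initial value problem]
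For $\nu=0$ and $C^3$ histories, each charge obeys, during a short time, an ODE in a $C^1$ field determined by the past. The continuation is therefore unique. So Theorem~\ref{thm.ret} gives regular, compatible data whose only solution breaks down in finite time. The histories may be extended to $(-\infty,t_0]$ in any timelike way without affecting the solution.
\end{rmk}

\begin{rmk}[on the mechanism and earlier ideas]
At small distances the acceleration fields can both supply energy and overcome the Coulomb repulsion. The second effect is related to optical binding \cite{BFG}; here the charges produce the binding wave themselves. Turning a collision into an equilibrium by rescaling goes back to McGehee \cite{McG}. Reducing rigid rotations to finitely many equations follows \cite{Scho,Schi}. Our fixed point argument combines propagated bounds with Schauder's theorem, as in \cite{GLY}. The neutral terms are not small here, however, and must be inverted along with their variable delays.
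\end{rmk}

\begin{rmk}[on what is not proved]
The retarded problem remains undecided for $2\le N\le6$, and for equal charges. We do not claim that the collisions are stable, or that the colliding solutions can be continued as solutions to $t=-\infty$. The regularity $r$ is arbitrary but finite. Equation \eqref{model} contains no radiation reaction.
\end{rmk}

\subsection{Organization of the paper}

Section~\ref{sec.unp} describes the massless problem and our hypothesis on it. Section~\ref{sec.con} derives the equation for the corrections. The persistence theorem is stated in Section~\ref{sec.form} and proved in Section~\ref{sec.proof}. Section~\ref{sec.further} contains complementary results for two charges. Section~\ref{sec.models} constructs the massless solutions which give Theorems~\ref{thm.ret} and~\ref{thm.wf}.

\section{The unperturbed problem}\label{sec.unp}

\subsection{Light-like collapses and their dominance condition}

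A \emph{link} is a triple $\lambda=(i,j,\pm)$ for which the coefficient $g_\lambda$ of $f_{ij}^\pm$ in \eqref{model} is not zero. We call $i$ its receiver and $j$ its source. In the $i$-th equation, $\sum_\lambda$ runs over the links with receiver $i$.

Let $\delta>0$, let $\Omega$ generate a one-parameter group of Lorentz transformations, and put
\[
M=\Omega-\delta\,\mathrm{Id},\qquad S(\sigma)=e^{\sigma M}.
\]
From \eqref{force} we read, for $S=S(\sigma)$,
\begin{equation}\label{cov}
V\cdot f=0,\qquad f(SR,SV;SW,SA)=e^{2\delta\sigma}S\,f(R,V;W,A).
\end{equation}
If $R$ and $W$ are null, then $G=\ell^{-2}(A-\ell^{-1}(R\cdot A)W)$ is orthogonal to $R$. In this case $f$ is linear in $A$, vanishes for $A=W$, and satisfies
\begin{equation}\label{nullforce}
R\cdot f=0,\qquad\text{and}\qquad f\cdot f=\ell^{-4}(R\cdot V)^2\,A\cdot A\quad\text{when }A\cdot W=0 .
\end{equation}

\begin{dfn}[light-like collapse]\label{dfn.col}
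A \emph{light-like collapse} consists of a generator $M$ with $S(\sigma)\to0$ as $\sigma\to\infty$, vectors $y_i$, numbers $P_i>0$ and shifts $h_\lambda$. With
\[
k_i=My_i,\quad W_\lambda=S(h_\lambda)k_j,\quad R_\lambda=y_i-S(h_\lambda)y_j,\quad \ell_\lambda=R_\lambda\cdot W_\lambda,
\]
we require:
\begin{enumerate}
\item[i)] each $k_i$ is null and future-directed;
\item[ii)] each $R_\lambda$ is null, with $\ell_\lambda>0$ for retarded links and $\ell_\lambda<0$ for advanced links;
\item[iii)] for each $i$,
\begin{equation}\label{equil}
P_i(M+2\delta)k_i=\sum_\lambda g_\lambda\,f(R_\lambda,k_i;W_\lambda,MW_\lambda).
\end{equation}
\end{enumerate}
\end{dfn}

Thus the null curves $X_i=S(\sigma)y_i$, with momenta $P_ie^{2\delta\sigma}\dot X_i$, satisfy the force law in \eqref{model}. The Minkowski adjoint of $M$ is $-(M+2\delta)$, and $MR_\lambda=k_i-W_\lambda$. Since $R_\lambda\cdot MR_\lambda=0$, we obtain
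\begin{equation}\label{ids}
R_\lambda\cdot k_i=\ell_\lambda,\qquad R_\lambda\cdot(M+2\delta)k_i=k_i\cdot W_\lambda .
\end{equation}

The \emph{gain} of a link is
\begin{equation}\label{gain}
b_\lambda=\frac{|g_\lambda|\,e^{-\delta h_\lambda}}{P_i\,|\ell_\lambda|}.
\end{equation}

\begin{dfn}[dominance]\label{dfn.dom}
Fix $\eta>0$. \emph{Row} $i$ consists of an inertial term, with source $i$ and size $1$, and of one term for each link $\lambda=(i,j,\pm)$, with source $j$ and size $b_\lambda e^{-\eta h_\lambda}$. Given numbers $c_1,\dots,c_N>0$, the \emph{weight} of a term with source $j$ is its size times $c_j$.

The collapse is \emph{$\eta$-dominated} if one can choose the $c_j$, and one \emph{pivot} term in each row, so that:
\begin{enumerate}
\item[i)] the $N$ pivots have distinct sources;
\item[ii)] in each row, the weight of the pivot exceeds the sum of the other weights.
\end{enumerate}
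\end{dfn}

This is an open condition on $\eta$, the gains and the shifts. Difference operators can react strongly to small changes of their delays \cite[Section 9.6]{HVL}, and the condition is designed to prevent this.

\subsection{Potentials of charges on helices}

Consider two distinct orbits of $K=\partial_t+\partial_\varphi$, in cylindrical coordinates. The source has radius $\rho'\le1$. The receiver has radius $\rho\le1$ and is displaced from the source by $z$ along the axis and by the angle $\varphi$. Contracting the retarded potential with $K$ gives
\begin{equation}\label{Phi}
\Phi=\frac QH,\qquad Q=1-\rho\rho'\cos\vartheta,\qquad H=T-\rho\rho'\sin\vartheta,\qquad\vartheta=T+\varphi,
\end{equation}
where the delay $T>0$ solves
\begin{equation}\label{delay}
T^2=z^2+\rho^2+\rho'^2-2\rho\rho'\cos\vartheta .
\end{equation}
The number $H$ is $\ell$. It is positive at every positive root, because the tangent lines of a unit circle do not re-enter the unit cylinder. Since $2H$ is the $T$-derivative of the difference of the two sides of \eqref{delay}, the root is unique and simple. The advanced potential is obtained by changing $\varphi$ to $-\varphi$.

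The potential is invariant under $K$, so its field satisfies $F_{\mu\kappa}K^\kappa=\partial_\mu\Phi$. Hence \emph{the spatial part of the force is $-\nabla\Phi$}. For a system of such orbits, let $\Psi^i$ be the sum of the potentials of the other charges, with the coefficients $e_j(1-\nu)$ and $e_j\nu$. If lengths and times are measured in units of $1/\omega$, timelike orbits solve \eqref{model} exactly when
\begin{equation}\label{rigid}
\Psi^i_z=\Psi^i_\varphi=0,\qquad m_i\gamma_i\rho_i=\omega e_i\Psi^i_\rho,\qquad\gamma_i=(1-\rho_i^2)^{-1/2}.
\end{equation}
Subscripts denote derivatives with respect to the position of the receiver.

To differentiate \eqref{Phi} we use
\begin{equation}\label{dT}
\partial_T\frac QH=\frac{\rho\rho'H\sin\vartheta-Q^2}{H^2},\qquad
(T_z,T_\varphi,T_\rho)=\frac{(z,\ \rho\rho'\sin\vartheta,\ \rho-\rho'\cos\vartheta)}{H}.
\end{equation}
For light-like orbits, $\rho=\rho'=1$, this gives
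\begin{equation}\label{dPhi}
\Phi_z=\frac{z\,(T\sin\vartheta-2Q)}{H^3},\quad
\Phi_\varphi=\frac{T(T\sin\vartheta-2Q)}{H^3}+\frac Q{H^2},\quad
\Phi_\rho=-\frac{\cos\vartheta}H+\frac{2Q\sin\vartheta}{H^2}-\frac{Q^3}{H^3}.
\end{equation}

\begin{lem}\label{lem.helix}
Let $\rho=\rho'=1$ and $x=|z|+\varphi$.
\begin{enumerate}
\item[a)] If $z=0$ and $0<\varphi<2\pi$, then $\Phi_z=0$, $\Phi_\varphi<0$ and $\Phi_\rho=\Phi_\varphi\tan(\vartheta/4)$, where $0<\vartheta<2\pi$ and $\vartheta\le\varphi+2$.
\item[b)] If $z\neq0$ and $x\equiv\epsilon\pmod{2\pi}$ with $\epsilon$ small, then $H=|z|+O(\epsilon)$ and
\[
\sgn(z)\Phi_z=\frac\epsilon{|z|}+O(\epsilon^2),\qquad\Phi_\varphi=\frac\epsilon{|z|}+O(\epsilon^2),\qquad\Phi_\rho=-\frac1{|z|}+O(\epsilon).
\]
\item[c)] As $|z|\to\infty$, we have $T,H=|z|+O(1)$ and
\begin{align*}
\bigl(\sgn(z)\Phi_z,\Phi_\varphi,\Phi_\rho\bigr)&=|z|^{-1}(\sin x,\sin x,-\cos x)+O(z^{-2}),\\
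\Phi_\varphi-\sgn(z)\Phi_z&=(1-\cos x)\,z^{-2}+O(|z|^{-3}).
\end{align*}
The errors keep their order when differentiated in $z$ and $\varphi$. If $z>0$ and $x\equiv\pi/2$, then $\Phi_z=z^{-1}+z^{-2}+O(z^{-3})$ and $\Phi_\rho=3z^{-2}+O(z^{-3})$.
\end{enumerate}
\end{lem}

\begin{proof}
a) Here $T=2\sin(\vartheta/2)$, with $\vartheta-2\sin(\vartheta/2)=\varphi$. Writing $c=\cos(\vartheta/2)$, we have $H=T(1-c)$ and $Q=T^2/2$. Then \eqref{dPhi} gives $\Phi_\varphi=-\frac12(1-c)^{-2}$ and $\Phi_\rho=-1/H$.

b) Equation \eqref{delay} gives $T=|z|+O(\epsilon^2)$ and $\vartheta\equiv\epsilon+O(\epsilon^2)$. Insert this in \eqref{dPhi}.

c) By \eqref{delay}, $T-|z|=\vartheta-x$ is a smooth function of $(x,1/|z|)$, periodic in $x$, and equal to $(1-\cos x)/|z|+O(z^{-2})$. The general expansions follow from \eqref{dPhi}. For $x\equiv\pi/2$ we have $T\sin\vartheta-2Q=z-2+O(z^{-1})$, $H=z-1+O(z^{-1})$ and $\cos\vartheta=-z^{-1}+O(z^{-2})$, which give the last two.
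\end{proof}

\section{Construction of perturbative solutions}\label{sec.con}

\subsection{Form of the solution}

Fix a light-like collapse and put $h_*=1+\max|h_\lambda|$. We look for
\begin{equation}\label{ansatz}
X_i(\sigma)=S(\sigma)Y_i(\sigma),\qquad Y_i=y_i+w_i,\qquad p_i=P_ie^{2\delta\sigma}\dot X_i,
\end{equation}
with $w=(w_1,\dots,w_N)$ small. The last relation fixes the parametrization. With $\D=\partial_\sigma+M$ we have $\dot X_i=S\D Y_i$.

The point of the source which acts on $X_i(\sigma)$ has parameter $\sigma+h$, where $h=h_\lambda+\theta_\lambda(\sigma)$ makes $R=Y_i(\sigma)-S(h)Y_j(\sigma+h)$ null. At $h=h_\lambda$, the derivative of the Minkowski square of $y_i-S(h)y_j$ is $-2\ell_\lambda\ne0$. So, near $w=0$, the light-cone condition reads
\begin{equation}\label{theta}
\theta_\lambda(\sigma)=\Theta_\lambda\bigl(w_i(\sigma),\,w_j(\sigma+h_\lambda+\theta_\lambda(\sigma))\bigr),
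\end{equation}
with $\Theta_\lambda$ smooth and $\Theta_\lambda(0,0)=0$. If $w$ is small in $C^1$, this has a unique small solution $\theta=\theta[w]$, as regular as $w$.

\subsection{The functional equation}

By \eqref{cov}, the force law for \eqref{ansatz} is $\F[w]=0$, where
\[
\F_i[w]=(\D+2\delta)\D Y_i-\frac1{P_i}\sum_\lambda g_\lambda\,f\bigl(R,\D Y_i;\,S(h)\D Y_j(\sigma+h),\,S(h)\D^2Y_j(\sigma+h)\bigr).
\]
This equation is autonomous, and $\F[0]=0$ by \eqref{equil}.

Let $Jw$ be the list of the values of $w_i,\dot w_i$ at $\sigma$ and of $w_j,\dot w_j$ at the points $\sigma+h_\lambda+\theta_\lambda$. Let $J_0w$ be the same list with $\theta=0$. The force is affine in $A$. Using \eqref{theta} to eliminate $h$ from $S(h)$, we get
\begin{equation}\label{struct}
\F_i[w]=\ddot w_i-a_i(Jw)-\sum_\lambda B_\lambda(Jw)\,\ddot w_j(\sigma+h_\lambda+\theta_\lambda),
\end{equation}
where $a_i$ and $B_\lambda$ are smooth near $0$, $a_i(0)=0$, and
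\begin{equation}\label{B0}
B_\lambda(0)A=\frac{g_\lambda}{P_i}\,f\bigl(R_\lambda,k_i;W_\lambda,S(h_\lambda)A\bigr).
\end{equation}
For any given functions $\theta_\lambda$ we define
\[
(\cN_\theta v)_i=v_i-\sum_\lambda B_\lambda(0)\,v_j(\sigma+h_\lambda+\theta_\lambda),\qquad
\cA w=Da(0)J_0w,\qquad\cL_\theta=\cN_\theta\partial_\sigma^2-\cA .
\]
Then $\cL_0$ is the linearization of $\F$ at $0$.

\subsection{The masses as first integrals}

The masses do not appear in $\F$. Put $V_i=\D Y_i=k_i+\D w_i$. By \eqref{cov},
\begin{equation}\label{first}
V_i\cdot\F_i[w]=\tfrac12(\partial_\sigma+2\delta)(V_i\cdot V_i).
\end{equation}
Therefore
\begin{equation}\label{mass}
p_i\cdot p_i=P_i^2e^{2\delta\sigma}\,V_i\cdot V_i
\end{equation}
is constant along solutions of $\F[w]=0$. A small solution gives a solution of \eqref{model} when these constants equal $m_i^2$. So we need a solution which tends to the equilibrium $w=0$ and has prescribed first integrals.

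\section{Precise formulation}\label{sec.form}

\subsection{The spaces}

For $\eta>0$, let $\W^k$ be the space of functions on $\R$ with $k$ locally bounded weak derivatives and
\[
\|v\|_k=\max_{0\le n\le k}\ \operatorname*{ess\,sup}_{\sigma}\ e^{\eta\sigma}|\partial_\sigma^nv(\sigma)|<\infty .
\]
We write $|v|_k$ for the same norm without the weight. For functions defined on a half-line, the suprema are taken there.

\subsection{The persistence theorem}

\begin{thm}\label{main}
Suppose that \eqref{model} has a light-like collapse which is $\eta$-dominated for some $\eta>2\delta$. Let $m_1,\dots,m_N>0$ and $r\ge3$ be arbitrary. Then there are $\sigma_0\in\R$ and $w_i\in C^r([\sigma_0-h_*,\infty))$, with $w_i,\dot w_i\to0$ at infinity, such that the curves
\[
X_i(\sigma)=S(\sigma)\bigl(y_i+w_i(\sigma)\bigr)
\]
are timelike and future-directed. For $\sigma\ge\sigma_0$ they are pairwise disjoint and solve \eqref{model}, with momenta
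\[
p_i=P_ie^{2\delta\sigma}S(\sigma)\bigl(k_i+o(1)\bigr).
\]
\end{thm}

All these curves end at the origin, since $S(\sigma)\to0$. The theorem requires no knowledge of the spectrum of $\cL_0$.

\section{Ingredients of the proof}\label{sec.proof}

We first invert $\cN_\theta$ and $\cL_\theta$. We then build an approximate solution which carries the masses, and correct it by a fixed point argument. A hat denotes the symbol of a translation invariant operator, so that $\cL_0(e^{s\sigma}v)=e^{s\sigma}\widehat\cL(s)v$. We will use repeatedly the identity
\begin{equation}\label{mvt}
v(\sigma+h+\theta)-v(\sigma+h+\theta')=(\theta-\theta')\int_0^1\dot v\bigl(\sigma+h+\theta'+t(\theta-\theta')\bigr)\,dt .
\end{equation}

\subsection{The neutral part}

Choose a compact interval $I\subset(2\delta,\infty)$, with nonempty interior, on which dominance holds with fixed pivots and fixed $c_j$.

\begin{lem}\label{lem.N}
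Let $\eta\in I$ and $k\ge1$. If $|\theta|_k$ is small, then $\cN_\theta$ is invertible on $\W^k$, with a bound independent of $\theta$. The operator $\cN_0^{-1}$ is convolution with a measure of finite $e^{\eta\sigma}$-weighted mass, and $\widehat\cN(s)^{-1}$ is bounded on the strip $-\operatorname{Re}s\in I$.
\end{lem}

\begin{proof}
Split $\R^4=\R k_i'\oplus\Sigma_i\oplus\R k_i$, where $\Sigma_i\oplus\R k_i=k_i^\perp$. The plane $\Sigma_i$ is Euclidean for $-A\cdot A$. By \eqref{B0} and \eqref{cov}, the matrix $B_\lambda(0)$ takes values in $k_i^\perp$. It annihilates $k_j$, because $f$ vanishes for $A=W$. Hence $\cN_\theta$ is block triangular, and its diagonal blocks on the first and third summands are the identity.

By \eqref{nullforce} and \eqref{ids}, the map $\Sigma_j\to\Sigma_i$ induced by $B_\lambda(0)$ is $b_\lambda$ times an isometry. By the chain rule, the shift $v\mapsto v(\sigma+h_\lambda+\theta_\lambda)$ has norm at most $e^{-\eta h_\lambda}(1+C|\theta|_k)$ on $\W^k$. Its inverse is a shift of the same type, with norm at most $e^{\eta h_\lambda}(1+C|\theta|_k)$.

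Write the middle block as $\Pi+\Pi'$, where $\Pi$ contains the pivots. Since their sources are distinct, $\Pi$ is invertible. In the norm $\max_j\|v_j\|_k/c_j$, Definition~\ref{dfn.dom} gives $\|\Pi^{-1}\Pi'\|\le\kappa<1$ for small $|\theta|_k$. The Neumann series gives the inverse. For $\theta=0$ it is an absolutely convergent series of constant shifts. The same estimate applies to the symbol.
\end{proof}

\subsection{The linear equation}

We have $\widehat\cL(s)=s^2\widehat\cN(s)-\widehat\cA(s)$, and $\widehat\cA(s)=O(|s|)$ on the strip for large $|s|$. By Lemma~\ref{lem.N}, $\widehat\cL(s)$ is invertible at all points of the strip with $|s|$ large. So the entire function $\det\widehat\cL$ is not identically zero, and it has finitely many zeros in the strip. \emph{From now on we fix $\eta$ in the interior of $I$ so that no zero lies on $\operatorname{Re}s=-\eta$.}

\begin{lem}\label{lem.L}
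If $|\theta|_r$ is small, then $\cL_\theta\colon\W^{r+2}\to\W^r$ is invertible, with a bound independent of $\theta$.
\end{lem}

\begin{proof}
Put $\mathcal M_\theta=\cN_\theta^{-1}\cL_\theta=\partial_\sigma^2-\cN_\theta^{-1}\cA$. The function $s^2\widehat{\mathcal M}_0(s)^{-1}-\mathrm{Id}$ is analytic and $O(1/|s|)$ in a thin strip around $\operatorname{Re}s=-\eta$. By Cauchy's estimate, it is square integrable on that line together with its derivative. It is therefore the symbol of convolution with a kernel $\psi$ such that $e^{\eta\sigma}\psi\in L^1$.

Integration from $+\infty$ inverts $\partial_\sigma\colon\W^{k+1}\to\W^k$. Thus $\mathcal M_0\colon\W^{r+2}\to\W^r$ has the bounded inverse $\partial_\sigma^{-2}(\mathrm{Id}+\psi*)$. Next,
\[
\mathcal M_0-\mathcal M_\theta=\cN_\theta^{-1}(\cN_0-\cN_\theta)\,\cN_0^{-1}\cA .
\]
The operator $\cN_0^{-1}\cA$ maps $\W^{r+2}$ to $\W^{r+1}$. By \eqref{mvt}, $\cN_0-\cN_\theta$ maps $\W^{r+1}$ to $\W^r$ with norm $O(|\theta|_r)$. So $\mathcal M_\theta$ is a small perturbation of $\mathcal M_0$ in operator norm, and the lemma follows.
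\end{proof}

\subsection{An approximate solution with the given masses}

Let $\mathcal P_n$ be the space of polynomials in $\sigma$ multiplied by $e^{-2n\delta\sigma}$.

\begin{lem}\label{lem.app}
There is a finite sum $\bar w=\sum_{n\ge1}w^{(n)}$, with $w^{(n)}\in\mathcal P_n$, such that $\F[\bar w]$ and each of its derivatives are $O(e^{-\eta\sigma})$ as $\sigma\to\infty$, and
\begin{equation}\label{w1}
2P_i^2\,k_i\cdot\D w_i^{(1)}=m_i^2e^{-2\delta\sigma}.
\end{equation}
\end{lem}

\begin{proof}
A translation invariant operator whose symbol is an entire square matrix, with determinant not identically zero, maps $\mathcal P_n$ onto itself. Indeed, a scalar symbol acts on $\mathcal P_n$ as a power of $\partial_\sigma+2n\delta$ times an invertible operator. The matrix case follows by using the adjugate.

Linearizing \eqref{first} gives
\[
k_i\cdot(\cL_0w)_i=(\partial_\sigma+2\delta)(k_i\cdot\D w_i).
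\]
Write each $(\cL_0w)_i$ in a basis of covectors containing $k_i$, and replace the component $k_i\cdot(\cL_0w)_i$ by $k_i\cdot\D w_i$. The determinant of the new symbol is a nonzero multiple of $(s+2\delta)^{-N}\det\widehat\cL(s)$. Hence there is $w^{(1)}\in\mathcal P_1$ which satisfies \eqref{w1} and annihilates the other components. The displayed identity then gives $\cL_0w^{(1)}=0$.

Derivatives and constant shifts preserve $\mathcal P_n$, and $\mathcal P_n\mathcal P_{n'}\subset\mathcal P_{n+n'}$. Apply Taylor's formula to \eqref{theta} and \eqref{struct}. It shows that $\F[w^{(1)}+\dots+w^{(n)}]$ has an asymptotic expansion with one term in each $\mathcal P_{n'}$, and that this expansion can be differentiated. Suppose that it starts in $\mathcal P_{n+1}$, as it does for $n=1$. Adding $w^{(n+1)}\in\mathcal P_{n+1}$ changes the leading term by $\cL_0w^{(n+1)}$, so that term can be cancelled. We stop when $2(n+1)\delta>\eta$.
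\end{proof}

\subsection{Propagated bounds and the fixed point}

Put $\wa=\bar w(\cdot+\tau)$ on $[-1-h_*,\infty)$. As $\tau\to\infty$, both $|\wa|_{r+3}$ and the norm $\|\F[\wa]\|_r$ on $[-1,\infty)$ tend to zero. For small $u\in\W^{r+2}$ define, on $\sigma\ge-1$,
\[
\theta=\theta[\wa+u],\qquad\mathcal R[u]=\cL_\theta u-\F[\wa+u].
\]

\begin{lem}\label{lem.R}
If $\varepsilon=\|u\|_{r+2}+|\wa|_{r+3}$ is small, then on $\sigma\ge-1$
\[
|\theta|_r\le C\varepsilon,\qquad\|\mathcal R[u]\|_r\le C\varepsilon\|u\|_{r+2}+\|\F[\wa]\|_r ,
\]
with $C$ independent of $u$ and $\tau$.
\end{lem}

\begin{proof}
Put $w=\wa+u$ and $\theta^{\rm a}=\theta[\wa]$. On $[-1-h_*,\infty)$ the weighted norms control the unweighted ones. Differentiating \eqref{theta} gives $|\theta|_r+|\theta^{\rm a}|_r\le C\varepsilon$. Subtracting the two versions of \eqref{theta} and applying \eqref{mvt} to $\wa$ gives
\[
\|\theta-\theta^{\rm a}\|_r\le C\|u\|_r+C\varepsilon\|\theta-\theta^{\rm a}\|_r .
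\]
Hence $\|\theta-\theta^{\rm a}\|_r\le C\|u\|_r$.

Call a term \emph{negligible} if its norm $\|\cdot\|_r$ is at most $C\varepsilon\|u\|_{r+2}$. Apply \eqref{mvt} to $u$ and $\dot u$ with $\theta'=0$, and to $\wa$ and its first two derivatives with $\theta'=\theta^{\rm a}$. All five differences are negligible. Thus, up to negligible terms,
\[
Jw-J\wa=J_0u,\qquad
\ddot w_j(\sigma+h_\lambda+\theta_\lambda)-\ddot w^{\rm a}_j(\sigma+h_\lambda+\theta^{\rm a}_\lambda)=\ddot u_j(\sigma+h_\lambda+\theta_\lambda).
\]
The functions $Jw$, $J\wa$ and $\ddot w^{\rm a}$ are $O(\varepsilon)$ in the norm $|\cdot|_r$. Taylor's formula for $a_i$ and $B_\lambda$ in \eqref{struct} now shows that $\F[w]-\F[\wa]-\cL_\theta u$ is negligible.
\end{proof}

The shifted $\ddot u$ is kept inside $\cL_\theta$, so the estimate loses no derivative.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\chi$ be smooth, equal to $0$ for $\sigma\le-1$ and to $1$ for $\sigma\ge0$. On the ball $\mathcal B=\{\|u\|_{r+2}\le\varrho\}$ define
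\[
\Gamma u=\cL_{\chi\theta}^{-1}\bigl(\chi\,\mathcal R[u]\bigr),\qquad\theta=\theta[\wa+u].
\]
By Lemmas~\ref{lem.L} and~\ref{lem.R},
\[
\|\Gamma u\|_{r+2}\le C(\varrho+|\wa|_{r+3})\varrho+C\|\F[\wa]\|_r.
\]
Taking $\varrho$ small and then $\tau$ large, we get $\Gamma\mathcal B\subset\mathcal B$.

The ball is convex, and it is compact in $C^2_{\rm loc}(\R)$ by the Arzel\`a--Ascoli theorem. If $u_n\to u$ in this topology, any limit point $v$ of $\Gamma u_n$ satisfies $\cL_{\chi\theta}v=\chi\mathcal R[u]$. So $v=\Gamma u$, and $\Gamma$ is continuous. The Schauder--Tychonoff theorem gives a fixed point $u$. On $\sigma\ge0$ the fixed point equation reads $\F[\wa+u]=0$.

Hence $w=\bar w+u(\cdot-\tau)$ is of class $C^r$ and solves $\F[w]=0$ on $[\tau,\infty)$. Since $\eta>2\delta$,
\[
V_i\cdot V_i=2k_i\cdot\D w_i^{(1)}+o(e^{-2\delta\sigma}).
\]
By \eqref{w1}, the constant \eqref{mass} equals $m_i^2$. So $X_i$ is timelike on $[\tau,\infty)$, and it is future-directed because $V_i$ is close to $k_i$. The vector $p_i$ in \eqref{ansatz} is then the momentum in \eqref{model}.

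Put $\sigma_0=\tau+h_*$. For $\sigma\ge\sigma_0$, the points given by \eqref{theta} lie on these timelike arcs. The vectors $R$ are null and nonzero, and their time orientation is given by the sign of $\ell_\lambda$. A timelike curve meets each half of a light cone at most once, so these are the retarded and advanced points of \eqref{model}. Finally, $X_i(\sigma)$ is null separated from a point of $X_j$ different from itself. It therefore cannot lie on the timelike curve $X_j$.
\end{proof}

\section{Further results}\label{sec.further}

\subsection{An obstruction for two retarded charges}

\begin{pro}
For $\nu=0$ and $N=2$ there is no light-like collapse.
\end{pro}

\begin{proof}
The sum in \eqref{equil} has a single term. Multiply it by $R_\lambda$. Then \eqref{nullforce} and \eqref{ids} give $k_i\cdot W_\lambda=0$, so these two null vectors are parallel. They have the same nonzero product with $R_\lambda$, hence they are equal. Thus $MR_\lambda=0$, which contradicts $S(\sigma)\to0$.
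\end{proof}

This does not exclude other types of collision. It explains why Theorem~\ref{thm.ret} uses more charges.

\subsection{Bound states of two like charges}

Driver \cite{Dri79} proved that two identical charges, released from rest far apart, have a unique symmetric collinear Wheeler--Feynman motion. For opposite charges near the speed of light, additional degrees of freedom were found by linear analysis and numerically \cite{AvB,ND}. The next result gives infinitely many exact solutions, at arbitrarily small speeds.

\begin{thm}\label{thm.bound}
Let $\nu=\frac12$, $N=2$, $g=e_1e_2>0$ and $0<d<g/\sqrt{m_1m_2}$. There is a sequence of solutions of \eqref{model}, defined for all times, of the form
\[
\mathbf x_i(t)=\Bigl(\frac{\rho_i}\omega\cos\omega t,\ \frac{\rho_i}\omega\sin\omega t,\ (-1)^i\frac d2\Bigr),
\]
along which $\rho_i\to0$ and $\rho_i\omega\to\infty$. If $m_1=m_2$, the data ``both charges at rest at distance $d$'' belong to infinitely many global solutions, no two of which are related by a Poincar\'e transformation.
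\end{thm}

\begin{proof}
We solve \eqref{rigid} with $\varphi=0$, so that $\vartheta=T$. The sum of the retarded and advanced potentials is even in $\varphi$, so $\Psi^i_\varphi=0$. Put $q=\rho_1\rho_2$. By \eqref{dT}, both axial equations hold if $qH\sin T=Q^2$, that is, if
\begin{equation}\label{axial}
q+q^{-1}=T\sin T+2\cos T .
\end{equation}
In this case $\partial_T(Q/H)=0$, and the radial equations become
\[
m_1\gamma_1\rho_1=\Lambda\rho_2,\qquad m_2\gamma_2\rho_2=\Lambda\rho_1,\qquad\Lambda=\omega g\,\frac{q-\cos T}{QH}.
\]

Take $T=2\pi n+\phi$, with $\phi$ in a compact subinterval of $(\pi/2,\pi)$ and $n$ large. Then \eqref{axial} determines $q\in(0,1)$, of order $1/n$. The relations $\rho_1\rho_2=q$ and $m_1\gamma_1\rho_1^2=m_2\gamma_2\rho_2^2$ determine the $\rho_i$, of order $n^{-1/2}$. The radial equations reduce to $\Lambda=\sqrt{m_1m_2\gamma_1\gamma_2}$, which determines $\omega>0$, of order $n$. Finally, \eqref{delay} determines $z=T+O(n^{-2})$.

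The axial distance $z/\omega$ is continuous in $\phi$, and it converges uniformly to $g|\cos\phi|/\sqrt{m_1m_2}$ as $n\to\infty$. By the intermediate value theorem it takes the value $d$ for each large $n$.

If $m_1=m_2$, then $\rho_1=\rho_2$. At $t=0$ the two velocities are equal and orthogonal to the separation. A boost and a translation bring both charges to rest, simultaneously, at $(0,0,\pm d/2)$. The proper accelerations $\gamma_i^2\rho_i\omega$ are invariant and tend to infinity, so a subsequence consists of inequivalent solutions.
\end{proof}

\section{Models covered by the persistence theorem}\label{sec.models}

\subsection{Two charges in Wheeler--Feynman electrodynamics}

\begin{proof}[Proof of Theorem~\ref{thm.wf}]
Put $g=e_1e_2$, $\mu=1-1/\alpha\in(0,1)$, $\epsilon_1=1$ and $\epsilon_2=-1$. The collapse lies in the subspace with coordinates $(u,x,v)=(t+z,x,t-z)$, where the scalar product is $\frac12(uv'+vu')-xx'$. Take $\delta=1$ and the boost $\Omega=\operatorname{diag}(\mu,0,-\mu)$, extended by zero to the remaining coordinate. Then $S(\sigma)\to0$. Set
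\[
y_i=-\Bigl(\frac1{1-\mu},\,\epsilon_i,\,\frac1{1+\mu}\Bigr),\qquad k_i=(1,\epsilon_i,1),\qquad n=(1,0,-1).
\]
The vector $k_i=My_i$ is null, $n\cdot k_i=0$, and $Mk_i=-k_i+\mu n$.

\emph{The links.} For $j\ne i$, the square of $R=y_i-S(h)y_j$ is $2e^{-h}\Xi(h)$, where
\[
\Xi(h)=\frac{\mu^2\cosh h-\cosh\mu h}{1-\mu^2}-1 .
\]
This function is even, equals $-2$ at $0$, has positive derivative for $h>0$, and tends to infinity. So it has exactly two zeros $h=\pm T$. At these zeros $\ell=-e^{-h}\Xi'(h)$. Thus $h=-T$ is the retarded link and $h=T$ the advanced one.

\emph{The forces.} For either link let $W=S(h)k_j$ and $A=MW=-W+\mu S(h)n$. The force is orthogonal to $k_i$, so $f=a_1k_i+a_2n$. Direct computation gives $\det(U,k_i,n)=-2\epsilon_i\,U\cdot k_i$ for every $U$. The vectors $R$, $G$ and $k_i-W$ lie in the plane $R^\perp$, by \eqref{ids}. Hence
\[
-2\epsilon_i\ell\,a_2=\det(R,k_i,f)=-|\ell|\det(R,W,G)=-\frac{\det(R,W,A)}{|\ell|}=\frac{2\epsilon_j\mu e^{-h}\ell}{|\ell|}.
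\]
So $a_2=\mu/\Xi'(T)$ for both links.

The second identity in \eqref{ids} reads $\ell+\mu R\cdot n=e^{-h}(1+\cosh\mu h)$. Together with $R\cdot f=0$, it gives
\[
a_1=-a_2\frac{R\cdot n}\ell=\frac1{\Xi'(T)}\Bigl(1+\frac{1+\cosh\mu h}{\Xi'(h)}\Bigr).
\]
The last fraction is odd in $h$. The mean of the two forces is therefore
\[
\frac{k_i+\mu n}{\Xi'(T)}=\frac{(M+2)k_i}{\Xi'(T)} .
\]
So \eqref{equil} holds with $P_i=g/\Xi'(T)$. This number is positive precisely because the charges have the same sign.

\emph{Dominance.} All gains \eqref{gain} equal $\frac12$. Take $c_1=c_2=1$ and the retarded links as pivots. The condition is $\frac12e^{\eta T}>1+\frac12e^{-\eta T}$, which holds for large $\eta$.

Theorem~\ref{main} applies. Along the resulting solution, $|t|\asymp e^{-(1-\mu)\sigma}$ and $x=-\epsilon_ie^{-\sigma}(1+o(1))$. The other transverse coordinate and $z-t$ are $o(e^{-\sigma})$. Also $p_i^0\asymp e^{(1+\mu)\sigma}$. These are the stated rates.
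\end{proof}

\subsection{Many charges with retarded interaction}

Let $\nu=0$. We first find a rigidly rotating system of light-like positive charges, and then make it contract. Place the charges at points $(z_i,\varphi_i)$ of the unit cylinder, so that $\Psi^i=\sum_{j\neq i}e_j\Phi(z_i-z_j,\varphi_i-\varphi_j)$.

\begin{pro}\label{pro.config}
For every $N\ge7$ there are $N$ distinct points on the unit cylinder and charges $e_i>0$ such that:
\begin{enumerate}
\item[i)] $\Psi^i_z=\Psi^i_\varphi=0$ and $\Psi^i_\rho>0$ for all $i$;
\item[ii)] the map from the positions and charges to $(\Psi^i_z,\Psi^i_\varphi)_{i}\in\R^{2N}$ has surjective derivative at this configuration;
\item[iii)] the conditions of Definition~\ref{dfn.dom} hold, for some $\eta>0$, with the shifts $h_{ij}=-T_{ij}$ and the gains $b_{ij}=e_j/(\Psi^i_\rho H_{ij})$.
\end{enumerate}
\end{pro}

The idea is the following. A large central charge $\sC$ sends a wave to two distant groups. In each group, a charge $\sD$ turns in this wave and sends a wave back, which keeps $\sC$ turning. The outward push on $\sD$ is balanced by a charge $\sB$ farther out. The push on $\sB$ is balanced by a very small companion $\sA$ at the same height, and $\sA$ is held in turn by $\sB$.

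\begin{proof}
\emph{Step 1: the unknowns.} We choose a large $Z\in2\pi\mathbb N$, and afterwards a large odd multiple $L$ of $\pi$. Put
\[
L_+=L,\qquad L_-=3L,\qquad\E_\pm=L/L_\pm .
\]
On the side $\pm z>0$ we use the outward coordinate $\zeta=|z|$. The potential $\Phi$ is even in $z$, so both sides obey the same formulas. The reference configuration is
\[
\begin{array}{l|c|c|c}
&\zeta&\varphi&\text{charge}\\\hline
\sC&0&0&L\\
\sD_\pm&L_\pm&0&e_{\sD_\pm}\\
\sB_\pm&L_\pm+Z&0&e_{\sB_\pm}\\
\sA_\pm&L_\pm+Z&\pi/2&0\\
\sE_l\ \ (1\le l\le N-7,\text{ on the side }+)&L-(l+1)Z&0&L^{-2}
\end{array}
\]
The $2N$ unknowns are the displacements of $\sD_\pm,\sB_\pm,\sE_l$ and the charges of $\sD_\pm,\sB_\pm,\sA_\pm$. Each $\sA$ is kept at the height of its $\sB$, at the angle $\varphi_\sB+\pi/2$. We use the phases
\[
x_i=\zeta_i+\varphi_i,\qquad\tilde x_i=\zeta_i-\varphi_i .
\]

\emph{Step 2: the limit $L\to\infty$.} By Lemma~\ref{lem.helix}c), for a particle $i\ne\sC$ the triple $(\Psi^i_\zeta,\Psi^i_\varphi,\Psi^i_\rho)$ converges to
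\begin{equation}\label{limit}
\E_\pm(\sin x_i,\sin x_i,-\cos x_i)+\sum_{j}e_j\,(\Phi_\zeta,\Phi_\varphi,\Phi_\rho),
\end{equation}
where $j\neq i$ runs over the particles $\sA,\sB,\sD$ of the same side. For the center,
\[
L\Psi^\sC_\varphi\to U_++U_-,\qquad L\Psi^\sC_z\to-U_++U_-,\qquad U_\pm=\E_\pm\sum_{j\in\{\sA_\pm,\sB_\pm,\sD_\pm\}}e_j\sin\tilde x_j .
\]
Likewise, $L\Psi^\sC_\rho$ tends to $-\sum_\pm\E_\pm\sum_je_j\cos\tilde x_j$. The errors are $O(1/L)$, in the $C^2$ norm with respect to the unknowns. The limit equations for the two sides decouple, those of $\sC$ being $U_\pm=0$. We drop the sign $\pm$ where possible.

\emph{Step 3: a solution of the limit equations.} In the reference configuration, $x_i\equiv\tilde x_i\equiv\pi$ for $\sD$, $\sB$ and $\sE_l$. All links among these particles have $\epsilon=0$ in Lemma~\ref{lem.helix}b). Since $e_\sA=0$, all equations hold except those of $\sA$. As $x_\sA\equiv3\pi/2$, the latter are
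\begin{equation}\label{eqA}
e_\sD\Phi_z(Z,\tfrac\pi2)=\E,\qquad e_\sD\Phi_\varphi(Z,\tfrac\pi2)+e_\sB\Phi_\varphi(0,\tfrac\pi2)=\E .
\end{equation}
They are linear in the two charges. By Lemma~\ref{lem.helix}a) and c), they have a unique solution, with
\[
e_\sD=\E\bigl(Z-1+O(Z^{-1})\bigr),\qquad e_\sB\,|\Phi_\varphi(0,\tfrac\pi2)|=\E Z^{-1}+O(Z^{-2}).
\]
Both charges are positive. The radial derivatives are
\begin{align*}
\Psi^\sD_\rho&=\E-e_\sB/Z=\E+O(Z^{-2}),&
\Psi^\sB_\rho&=\E-e_\sD/Z=\E Z^{-1}+O(Z^{-2}),\\
\Psi^\sA_\rho&=\bigl(3-\tan(\vartheta_0/4)\bigr)\E Z^{-1}+O(Z^{-2}),&
\Psi^{\sE_l}_\rho&\ge\tfrac12-O(Z^{-2}),\\
\lim L\Psi^\sC_\rho&=\textstyle\sum_\pm\E_\pm(e_{\sD_\pm}+e_{\sB_\pm})=\tfrac{10}9Z+O(1).
\end{align*}
Here $\vartheta_0$ is the angle $\vartheta$ of the link from $\sB$ to $\sA$. We have $\vartheta_0\le\frac\pi2+2<\frac{4\pi}3$, so $\tan(\vartheta_0/4)<\sqrt3$. Hence all these quantities are positive for large $Z$.

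\emph{Step 4: nondegeneracy.} Consider a variation, denoted by $d$, in the kernel of the linearized limit equations. We use \eqref{limit} and Lemma~\ref{lem.helix}a), b). Each line below uses the preceding ones.
\begin{enumerate}
\item $d(\Psi^\sB_\varphi-\Psi^\sB_\zeta)=\Phi_\varphi(0,\frac{3\pi}2)\,de_\sA$. So $de_\sA=0$.
\item $d(\Psi^\sD_\varphi-\Psi^\sD_\zeta)=2e_\sB Z^{-1}(d\tilde x_\sB-d\tilde x_\sD)$. So $d\tilde x_\sB=d\tilde x_\sD$.
\item $d\Psi^\sD_\varphi=-\E\,dx_\sD$. So $dx_\sD=0$.
\item $d\Psi^\sB_\varphi=-(\E-e_\sD/Z)\,dx_\sB$. So $dx_\sB=0$.
\item $dU=-\E(e_\sD+e_\sB)\,d\tilde x_\sD$. So $\sD$, $\sB$ and $\sA$ are not displaced.
\item The two equations \eqref{eqA} give $de_\sD=de_\sB=0$.
\item For $\sE_l$, the variation of $\Psi_\varphi+\Psi_\zeta$ is $-2\E\,dx_{\sE_l}$. That of $\Psi_\varphi-\Psi_\zeta$ is a nonzero multiple of $d\tilde x_{\sE_l}$. So $\sE_l$ is not displaced.
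\end{enumerate}
The Jacobian is therefore invertible. For large $L$, the exact equations have a solution at distance $O(1/L)$ from the reference one, with invertible Jacobian and with all $\Psi^i_\rho>0$.

\emph{Step 5: the sign of $e_\sA$.} We examine the exact equation $\Psi^\sB_\varphi-\Psi^\sB_\zeta=0$. By Lemma~\ref{lem.helix}c), the center contributes $2L/L_\pm^2+O(L^{-2})$, and the opposite group contributes $O(L^{-2})$. The particle $\sD$ contributes $O(L^{-2})$ by Lemma~\ref{lem.helix}b), since $\epsilon=O(1/L)$. The $\sE_l$ contribute $O(L^{-2})$, the order of their charges. Hence
\[
e_\sA\Phi_\varphi(0,\tfrac{3\pi}2)+2L/L_\pm^2=O(L^{-2}).
\]
Since $\Phi_\varphi(0,\frac{3\pi}2)<0$, we get $e_\sA>0$ for large $L$. This proves i) and ii).

\emph{Step 6: dominance.} Take $\eta=(\log3)/L$, and let $\beta_{ij}$ be the limit as $L\to\infty$ of the size $b_{ij}e^{\eta T_{ij}}$. The factor $e^{\eta T_{ij}}$ tends to $1$ within a group. It tends to $3$ between $\sC$ and the group $+$, and to $27$ between $\sC$ and the group $-$. All $\beta_{ij}$ are finite. They vanish for links between the two groups, and for links with source $\sA_\pm$ or $\sE_l$. By Step 3, as $Z\to\infty$,
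\begin{gather*}
\beta_{\sD_+\sC}\to3,\qquad\beta_{\sD_-\sC}\to27,\qquad
\beta_{\sC\sD_+}\to3\cdot\tfrac9{10},\qquad\beta_{\sC\sD_-}\to27\cdot\tfrac1{10},\\
\beta_{\sB_+\sC}/Z\to3,\qquad\beta_{\sB_-\sC}/Z\to27,\qquad\beta_{\sB\sD}/Z\to1,\qquad
\beta_{\sD\sB},\ \beta_{\sC\sB}=O(Z^{-2}).
\end{gather*}
Choose $c_\sC=1$, $c_{\sD_+}=4$, $c_{\sD_-}=20$ and $c_{\sB_\pm}=50Z$. The pivot of row $\sC$ is the link from $\sD_-$, and the pivot of row $\sD_-$ is the link from $\sC$. All other pivots are the inertial terms. Their sources are distinct. To leading order in $Z$, the required inequalities are
\[
\begin{array}{l|l}
\text{row}&\text{pivot}>\text{other terms}\\\hline
\sC&2.7\cdot20>1+2.7\cdot4\\
\sD_-&27>20\\
\sD_+&4>3\\
\sB_+&50Z>3Z+4Z\\
\sB_-&50Z>27Z+20Z
\end{array}
\]
They hold once $Z$ is fixed large enough. The rows $\sA_\pm$ and $\sE_l$ hold if we give these particles large numbers $c_j$. This does not affect the other rows in the limit, since terms with these sources vanish there. All inequalities are strict, so they hold for large $L$.
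\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.ret}]
Let $\Omega$ generate the rotation about the $z$-axis, and let $\delta>0$ be small. Put $y_i=(-1/\delta,\mathbf y_i)$, where $\mathbf y_i$ has cylindrical coordinates $(\rho_i,\varphi_i,z_i)$ with
\[
(1+\delta^2)\rho_i^2+\delta^2z_i^2=1 .
\]
Then $k_i=(1,(\Omega-\delta)\mathbf y_i)$ is null and future-directed. Moreover,
\[
y_i-S(h)y_j=\Bigl(\frac{e^{-\delta h}-1}\delta,\ \mathbf y_i-e^{-\delta h}e^{h\Omega}\mathbf y_j\Bigr)
\]
extends smoothly to $\delta=0$. There the retarded shift is the simple root $h=-T_{ij}$, with $\ell=H_{ij}>0$. So the shifts, the numbers $\ell_\lambda$ and both sides of \eqref{equil} are smooth functions of the positions and of $\delta$, up to $\delta=0$.

Write $P_i=e_i\pi_i$ and divide \eqref{equil} by $e_i$. Both sides are orthogonal to $k_i$, so it suffices to solve for the spatial components. At $\delta=0$ these equations are
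\[
\Psi^i_z=0,\qquad\Psi^i_\varphi=0,\qquad\pi_i=\Psi^i_\rho .
\]
By Proposition~\ref{pro.config} and the implicit function theorem, they can be solved for all small $\delta>0$, with $e_i>0$ and $\pi_i>0$. This gives a light-like collapse. Its gains and shifts are close to those of Proposition~\ref{pro.config}iii), so it is $\eta$-dominated, and $\eta>2\delta$ for small $\delta$. Fix such a $\delta$. The charges are now fixed, independently of the masses and of $r$.

Apply Theorem~\ref{main}. On each curve, $t=-\delta^{-1}e^{-\delta\sigma}(1+o(1))$. At equal times the parameters $\sigma$ of the different curves therefore differ by $o(1)$. Hence
\[
|\mathbf x_i(t)-\mathbf x_j(t)|=\delta|t|\bigl(|\mathbf y_i-\mathbf y_j|+o(1)\bigr),\qquad
p_i^0(t)=\frac{P_i+o(1)}{\delta|t|},
\]
as claimed.
\end{proof}

The same configuration also gives solutions which need no prescribed past.

\begin{pro}\label{pro.retbound}
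Let $\nu=0$ and $N\ge7$. For any masses there are positive charges for which \eqref{model} has a rigidly rotating timelike solution, defined for all times.
\end{pro}

\begin{proof}
Let the radii vary near $1$, and write the last equation of \eqref{rigid} as
\[
1-\rho_i^2=\omega^{-2}\Bigl(\frac{m_i\rho_i}{e_i\Psi^i_\rho}\Bigr)^2 .
\]
For $\omega^{-2}=0$, the configuration of Proposition~\ref{pro.config} with $\rho_i=1$ solves this equation and the first two of \eqref{rigid}. The derivative of the whole system is surjective, by ii). So there are nearby solutions for all large $\omega$, and they have $\rho_i<1$.
\end{proof}

\end{document}
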